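\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}_0}

\begin{document}

\title{On negative eigenvalues of two-dimensional Schr\"odinger operators and positive multivalued solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number $N$ of negative eigenvalues of a two-dimensional Schr\"odinger operator equals, up to an absolute constant factor, the least number of punctures after which the lift of the operator to the universal covering is non-negative. The potential is an arbitrary real non-atomic Radon measure, and the coupling constant is not changed. For potentials in $L^r_{\rm loc}$, $r>1$, the number $N$ is therefore comparable to the least number of branch points of a positive multivalued zero-energy solution. This extends the Allegretto--Piepenbrink theorem from $N=0$ to all $N$ and gives a converse to the Otal--Rosas bound. It also yields an estimate $N\le 1+\Xi$ in which $\Xi$ is finite exactly when $N$ grows at most linearly in the coupling constant.
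\end{abstract}
\noindent
{\bf Keywords}: Negative eigenvalues; Schr\"odinger operators; Singular potentials; Positive solutions; Covering surfaces.

\section{Introduction}

Let $\nu$ be a real Radon measure on $\R^2$. The Schr\"odinger operator $-\Delta-\nu$ corresponds to the quadratic form
$$
\E_\nu[w]=\int_{\R^2}|\nabla w|^2\,dx-\int_{\R^2}w^2\,d\nu ,
$$
and the number of its negative eigenvalues is the Morse index $N_-(\E_\nu)$.

The Cwikel--Lieb--Rozenblum inequality fails in the plane. Its known substitutes combine logarithmically weighted integrals of the potential with Orlicz or $L^r$ norms (see \cite{Sol,LS,Sh,GN}). Karuhanga and Shargorodsky \cite{KS} obtained such an estimate for $\nu=V\mu$, where $V\ge0$ and $\mu$ is Ahlfors regular; see \cite{Roz} for later developments and \cite{NR} for two-sided estimates in the subcritical case. The estimate in \cite{KS} does not give a necessary condition for semi-classical behaviour, and that paper raises the problem of finding a bound
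\begin{equation}\label{ideal}
N_-(\E_\nu)\le 1+\Xi(\nu)
\end{equation}
such that $\Xi(\lambda\nu)=O(\lambda)$, and $\Xi(\nu)$ is finite whenever $N_-(\E_{\lambda\nu})=O(\lambda)$ as $\lambda\to+\infty$. Sign-changing potentials are harder still, since a bound in terms of the positive part of $\nu$ ignores all cancellation.

Two classical results give an exact answer for potentials of arbitrary sign. On the line, Sturm's theory identifies $N_-$ with the least number of points at which a Dirichlet condition must be imposed to make the operator non-negative. In any dimension, the Allegretto--Piepenbrink theorem says that $N_-=0$ if and only if the zero-energy equation has a positive solution (\cite{Al,Pi,Ag}). Finiteness of $N_-$ can also be recognised from positive solutions outside a compact set (\cite{FC,De}), but this says nothing about its size.

Points of the plane have zero capacity, so removing them does not affect the operator. We use them as branch points instead. Let $\beta(\nu)$ be the least cardinality of a set $Z$ such that the lift of $\E_\nu$ to the universal covering of $\R^2\setminus Z$ is non-negative. Our main result, Theorem \ref{mainthm}, states that
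\begin{equation}\label{intro}
N_-(\E_\nu)+1\le\beta(\nu)\le C\,N_-(\E_\nu)
\end{equation}
for every non-atomic $\nu$ with $N_-(\E_\nu)\ge1$, where $C$ is an absolute constant. The same potential appears in all three terms. An estimate of type \eqref{ideal} for potentials of arbitrary sign follows (Corollary \ref{corXi}).

For regular potentials, the first inequality in \eqref{intro} is essentially the bound on small eigenvalues due to Otal and Rosas \cite{OR} and to Ballmann, Matthiesen and Mondal \cite{BMM1,BMM2}, which rests on a method of S\'evennec \cite{Se}. The contribution of this paper is the second inequality, which we have not found in the literature even for smooth $\nu\ge0$. It shows that, with suitably chosen punctures, this topological bound is of the right order for every operator.

The proof has to overcome three difficulties.\\
1) The measure $\nu$ does not show where the punctures should go. It changes sign, and it may contain any number of wells that only just fail to bind. By minimising a regularised determinant, we find a ground state representation with a positive potential of total mass $O(N_-)$ in which all sets of small mass are far from binding (Lemmas \ref{gauge} and \ref{mass}).\\
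2) This information is quadratic, whereas coverings are best controlled by isoperimetric inequalities. We pass from one to the other by a minimax argument (Lemma \ref{kappa}).\\
3) A single set of punctures has to serve all test functions. We find $O(N_-)$ disjoint well connected clusters that control every function (Lemma \ref{clusters}), and show that three punctures suffice for each cluster (Lemma \ref{cover}).

Several tools come from graph theory. The use of a normalised eigenfunction map together with the random partitions of \cite{KPR} is due to Lee, Oveis Gharan and Trevisan \cite{LOT}. Lemma \ref{separator} adapts the arguments of Lipton and Tarjan \cite{LT} and Baker \cite{Ba}. Lemmas \ref{two} and \ref{three} are suggested by the metric of Robertson and Seymour \cite{RS}, and Lemma \ref{clusters} is a form of expander decomposition (cf.\ \cite{KVV}). On the analytic side, the constancy of a sum of squares of eigenfunctions in Lemma \ref{gauge} is familiar from extremal metrics (cf.\ \cite{Na}), and Lemma \ref{cover} is an analogue of Ahlfors' inequality for covering surfaces \cite{Ah}.

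Section \ref{aux} contains the facts about planar graphs that we need, and Section \ref{main} contains the statements. Section \ref{discrete} reduces the second inequality in \eqref{intro} to a discrete one, which is proved in Section \ref{proof}. The corollaries are derived in Section \ref{corproof}, and sharpness is discussed in Section \ref{remarks}. The Appendix gives a proof of the first inequality that covers measures.

\section{Auxiliary material}\label{aux}

Let $\mathcal T$ be a finite simplicial triangulation of the sphere $\Sp$, with vertex set $X$ and edge set $E$. A set $S\subseteq X$ is called connected if it induces a connected subgraph. We write $E(S)$ for the set of edges with both ends in $S$, and $\partial S$ for the set of edges with exactly one end in $S$. Non-negative functions on $X$ or $E$ are treated as measures, and $\mu(f):=\sum_x\mu(x)f(x)$. For $e=xy$, put $|\nabla_ef|:=|f(x)-f(y)|$. If $f\ge0$, then
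\begin{equation}\label{coarea}
\mu(f)=\int_0^\infty\mu(\{f>t\})\,dt,\qquad \sum_e\kappa_e|\nabla_ef|=\int_0^\infty\kappa(\partial\{f>t\})\,dt .
\end{equation}
Edge lengths $\ell_e\ge0$ define a shortest path pseudometric $d$ with closed balls $B(x,r)$. Conductances $c_e>0$ define the form
$$
\D[f]:=\sum_ec_e|\nabla_ef|^2 .
$$

The vertices of the dual graph are the triangles of $\mathcal T$. We use the following standard facts (see \cite[Ch.~4]{Di}). The edges not crossed by a spanning tree of either graph form a spanning tree of the other. Fundamental cycles of one of these trees cross the fundamental cuts of the other. The sets $\partial S$ are precisely those crossed by dual cycles mod~2, and the dual cycle is simple if $S$ and $X\setminus S$ are non-empty and connected.

\begin{theorem}\label{KPR}{\rm(\cite{KPR}; see \cite[Section 2]{LOT})}
There is an absolute constant $\alpha\ge1$ such that, for any $\ell$ and any $\Delta>0$, each of the following properties is possessed by some random partition of $X$ into sets of diameter at most $\Delta$:\\
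{\rm(a)} every ball $B(x,\Delta/\alpha)$ lies in a single part with probability at least $1/2$;\\
{\rm(b)} every edge $e$ joins different parts with probability at most $\alpha\ell_e/\Delta$.
\end{theorem}

\begin{corollary}\label{local}
For any $\ell$, $c$, $\mu$ and $f\ge0$, there are functions $0\le f_i\le f$ with disjoint supports of diameter at most $1/2$ such that $\sum_i\mu(f_i^2)\ge\frac12\mu(f^2)$ and
$$
\sum_i\D[f_i]\le2\D[f]+16\alpha^2\sum_{xy\in E}c_{xy}\ell_{xy}^2\min\{f(x),f(y)\}^2 .
$$
\end{corollary}
\begin{proof}
Take the partition $\{U_i\}$ from (a) with $\Delta=1/2$. Put $\chi_i:=\min\{1,2\alpha\,d(\cdot,X\setminus U_i)\}$ and $f_i:=f\chi_i$. The first inequality holds on average, and hence for some realisation. The second follows from $\sum_i\chi_i^2\le1$, $\sum_i|\nabla_e\chi_i|^2\le8\alpha^2\ell_e^2$ and
$$
f_i(y)-f_i(x)=(f(y)-f(x))\chi_i(y)+f(x)(\chi_i(y)-\chi_i(x)),
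$$
where the ends are named so that $f(x)\le f(y)$.
\end{proof}

\begin{lemma}\label{separator}
For every $\varepsilon\in(0,1)$ there is $K(\varepsilon)$ with the following property. Let $m$ be a measure on $X$ with $m(B(x,1/2))\le1$ for all $x$. Then there are a set $Y\subseteq X$ and functions $\chi_i:X\to[0,1]$ with disjoint supports such that
\begin{gather*}
m(Y)\le\varepsilon m(X),\qquad m(\supp\chi_i)\le K(\varepsilon),\qquad \sum_i\chi_i=1\ \text{ on }X\setminus Y,\\
\sum_i|\nabla_e\chi_i|\le4\ell_e\ \text{ for all }e,\qquad \sum_i|\nabla_e\chi_i|\le\varepsilon\ell_e\ \text{ for }e\in E(X\setminus Y).
\end{gather*}
\end{lemma}
\begin{proof}
Put $L:=4\varepsilon^{-2}$ and $K:=6(4L+1)/\varepsilon$. Fix a vertex $o$, a shortest path tree $T$ rooted at $o$, and the complementary dual tree $T^*$. Let $\delta:=d(o,\cdot)$. By averaging, there is $t$ such that the set where $\dist(\delta-t,L\mathbb Z)<1/\varepsilon$ has measure at most $\varepsilon m(X)/2$. Split $X$ into the layers $\{jL\le\delta-t<(j+1)L\}$.

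Let $A$ be a layer. Assign the weight $m(x)$ of each $x\in A$ to one triangle containing $x$. One can mark at most $m(A)/K$ triangles so that, after their removal, every component of $T^*$ has weight at most $K$. To do so, root $T^*$, mark a lowest node whose subtree has weight greater than $K$, discard this subtree, and repeat. Let $P_A$ be the set of vertices of $A$ on the paths of $T$ from $o$ to the vertices of the marked triangles.

Let $U$ be a component of $A\setminus P_A$. It misses these paths, so no triangle meeting $U$ is marked. An edge of $T^*$ at a marked triangle corresponds to a fundamental cycle of $T$. This cycle misses $U$ and separates the two halves of $T^*$. Hence all triangles meeting $U$ lie in one of the remaining components of $T^*$, and $m(U)\le K$.

Let $P:=\bigcup_AP_A$, and let $U_i$ be all the components just described. Put
$$
\chi:=\min\{1,\ \varepsilon\dist(\delta-t,L\mathbb Z),\ 4d(\cdot,P)\},\qquad \chi_i:=\chi1_{U_i},\qquad Y:=\{\chi<1\}.
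$$
The set $P$ is a union of at most $3m(X)/K$ pieces of shortest paths of length at most $L$. The $1/4$-neighbourhood of each piece is covered by $4L+1$ balls of radius $1/2$. Therefore $m(Y)\le\varepsilon m(X)$.

If an edge $xy$ joins different layers, then $\chi(x)+\chi(y)\le\varepsilon|\delta(x)-\delta(y)|\le\varepsilon\ell_{xy}$. Otherwise its ends lie in the same $U_i$, or one of them lies in $P$. In these cases $\sum_i|\nabla_{xy}\chi_i|=|\nabla_{xy}\chi|$, which is at most $4\ell_{xy}$ and vanishes if $x,y\notin Y$.
\end{proof}

In the next two lemmas, $\mu$ and $\kappa$ are measures on $X$ and $E$ such that
\begin{equation}\label{exp}
\mu(X)=1,\qquad \kappa(\partial S)\ge\mu(S)(1-\mu(S)),\quad\forall S\subseteq X .
\end{equation}
A connected set $S$ is called {\it $t$-small} if $\kappa(\partial S)\le t$ and $\mu(S)\le1/2$. In this case $\mu(S)\le2t$. Thus, if a $t$-small set and a $t'$-small set intersect or are adjacent, and $t+t'\le1/4$, then their union is $(t+t')$-small.

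\begin{lemma}\label{two}
There are vertices $z_1,z_2$ that do not lie in a common $\frac1{20}$-small set.
\end{lemma}
\begin{proof}
Give each dual edge the length $\kappa_e$ of the edge it crosses. Fix a triangle $o$ and a vertex $z_1$ of $o$. Let $\delta$ be the dual distance from $o$, let $T^*$ be a dual shortest path tree rooted at $o$, and let $T$ be the complementary tree. Choose $z_2$ so that every component of $T\setminus\{z_2\}$ has measure at most $1/2$.

Suppose that $z_1,z_2\in S$, where $S$ is $t$-small and $t=1/20$. By \eqref{exp}, the components of $X\setminus S$ of measure at most $1/2$ have total measure at most $2t$. So one component $A$ has $\mu(A)\ge4/5$. Both $A$ and $X\setminus A$ are connected. Hence $\partial A$ is crossed by a simple dual cycle $v_0,v_1,\dots,v_r=v_0$ of length at most $t$.

Let $P_j$ be the path of $T^*$ from $o$ to $v_j$, and let $\delta_0:=\min_j\delta(v_j)$. Since $z_1\notin A$, every dual path from $o$ to a triangle with a vertex in $A$ meets the cycle. So $\delta\ge\delta_0$ on such triangles, while $\delta(v_j)\le\delta_0+t$. It follows that the edges of $E(A)$ crossed by $P_j$ have total weight at most $t$.

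Let $S_j\not\ni z_2$ be the set whose boundary is crossed by the mod 2 cycle $P_0+v_0v_1+\dots+v_{j-1}v_j+P_j$. Then $S_0=\emptyset$ and $S_r=A$. The symmetric difference of $S_{j-1}$ and $S_j$ is either empty or the side of a fundamental cut of $T$ not containing $z_2$. Its measure is therefore at most $1/2$. Hence $1/4\le\mu(S_j\cap A)\le3/4$ for some $j$. But $\kappa(\partial(S_j\cap A))\le3t<3/16$, contrary to \eqref{exp}.
\end{proof}

\begin{lemma}\label{three}
There is a set $Z_0$ of at most three barycentres of cells of $\mathcal T$ with the following property. If $E'\subseteq E$ and $\kappa(E')\le1/120$, then the graph $(X,E\setminus E')$ has a component $\Gamma$ with $\mu(\Gamma)>1/2$. Moreover, either $\Gamma$ meets $Z_0$, or $Z_0$ meets three different components of $\Sp\setminus\Gamma$.
\end{lemma}
\begin{proof}
Pass to the barycentric subdivision. Give both halves of an edge $e$ the weight $\kappa_e$, and give the other edges and the new vertices the weight zero. Condition \eqref{exp} is preserved. Below, small sets are taken in the subdivision, and $t:=1/60$.

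If some vertex lies in no $t$-small set, let $Z_0$ consist of this vertex. Otherwise, take $z_1,z_2$ from Lemma \ref{two} and join them by a path. Let $z_3$ be its first vertex not lying in a common $t$-small set with $z_1$. Then $z_1$ and $z_3$ lie in a common $2t$-small set, so $z_3$ and $z_2$ cannot lie in a common $t$-small set. Put $Z_0:=\{z_1,z_2,z_3\}$.

The components of $(X,E\setminus E')$ of measure at most $1/2$ have total measure at most $4\kappa(E')<1$, so $\Gamma$ exists. The barycentres in any component of $\Sp\setminus\Gamma$ form a connected set of measure less than $1/2$. Its boundary edges of positive weight are halves of edges from $E'$, so this set is $t$-small. The assertion now follows from the choice of $Z_0$.
\end{proof}

\section{The main result}\label{main}

The proof allows a domain and a coefficient at no extra cost. Let $\Omega\subseteq\R^2$ be open, let $0\le a\in L^\infty(\Omega)$, and let $\nu=\nu_+-\nu_-$, where $\nu_\pm$ are positive Radon measures on $\Omega$. Put
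$$
\E_\nu[w]:=\int_\Omega a|\nabla w|^2\,dx-\int_\Omega w^2\,d\nu,\qquad w\in\Lip(\Omega),
$$
where $\Lip$ denotes real Lipschitz functions with compact support. Taking for $a$ the indicator function of a domain, one covers Neumann and Robin problems with rough boundaries.

The Morse index $N_-(\mathbf q)$ of a quadratic form $\mathbf q$ is the supremum of the dimensions of subspaces on which $\mathbf q$ is negative definite. Mollification shows that $\Lip$ may be replaced by $C_0^\infty$ throughout. If $\E_\nu$ is semibounded and closable, and the corresponding operator has no negative essential spectrum, then $N_-(\E_\nu)$ is the number of its negative eigenvalues, with multiplicities.

For a finite set $Z\subset\R^2$, let $p:\Sigma_Z\to\R^2\setminus Z$ be the universal covering. The Euclidean metric, the function $a$ and the measure $\nu$ lift to $\Sigma_Z$ sheet by sheet. They define a form $\widetilde\E_{\nu,Z}$ on $\Lip(p^{-1}(\Omega))$. Set
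$$
\beta(\nu):=\min\{|Z|:\ \widetilde\E_{\nu,Z}\ge0\},
$$
with $\beta(\nu):=\infty$ if there is no such $Z$. Clearly, $\beta(\nu)=0$ if and only if $N_-(\E_\nu)=0$.

\begin{theorem}\label{mainthm}
There is an absolute constant $C$ such that
\begin{equation}\label{upper}
\beta(\nu)\le C\,N_-(\E_\nu)
\end{equation}
for all $\Omega$, $a$ and $\nu$. If $\nu$ has no atoms and $N_-(\E_\nu)\ge1$, then also
\begin{equation}\label{lower}
N_-(\E_\nu)\le\beta(\nu)-1 .
\end{equation}
\end{theorem}

In the corollaries, $\Omega=\R^2$, $a\equiv1$, and $\nu$ has no atoms. A {\it multivalued solution} of $-\Delta u=Vu$ branched over $Z$ is a weak solution of the lifted equation on $\Sigma_Z$.

\begin{corollary}\label{corAP}
Let $\nu=V\,dx$, where $V\in L^r_{\rm loc}(\R^2)$ is real and $r>1$. If $N_-(\E_\nu)=N<\infty$, then $-\Delta u=Vu$ has a positive multivalued solution branched over at most $CN$ points. Conversely, if it has a positive multivalued solution branched over $n\ge1$ points, then $N_-(\E_\nu)\le n-1$.
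\end{corollary}

\begin{corollary}\label{corscreen}
If $N_-(\E_\nu)=N<\infty$, then there is a set $Z$ of at most $CN$ points such that $\E_\nu\ge0$ on every simply or doubly connected domain that misses $Z$. In particular, the Dirichlet condition on any unbounded closed connected set containing $Z$ removes all negative eigenvalues.
\end{corollary}

Let $s(\nu,Z)\in[0,\infty]$ be the infimum of those $s>0$ for which $\widetilde\E_{\nu/s,Z}\ge0$. For $|Z|\ge2$, the surface $\Sigma_Z$ is conformally a disc. So $s(\nu,Z)$ is the best constant in the inequality $\int w^2\,d\tilde\nu\le s\int|\nabla w|^2$ on the unit disc, where $\tilde\nu$ is the lift of $\nu$. Put
$$
s_n(\nu):=\inf_{|Z|\le n}s(\nu,Z),\qquad \Xi(\nu):=\sup_{n\ge2}\,(n-1)s_n(\nu).
$$

\begin{corollary}\label{corXi}
Estimate \eqref{ideal} holds, and $\Xi(\lambda\nu)=\lambda\Xi(\nu)$ for $\lambda>0$. Moreover, $N_-(\E_{\lambda\nu})=O(\lambda)$ as $\lambda\to+\infty$ if and only if $\Xi(\nu)<\infty$.
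\end{corollary}

\section{Reduction to a discrete problem}\label{discrete}

Let $X_0\subseteq X$. We call a real symmetric matrix $q=(q_{xy})_{x,y\in X_0}$ a {\it discrete Schr\"odinger form} if its off-diagonal entries are non-positive and vanish unless $xy\in E$.

Given a finite set $Z\subset\Sp$, lift the vertices and edges that miss $Z$ to the universal covering of $\Sp\setminus Z$. A finitely supported function $u$ on the lifted vertices is {\it admissible} if it vanishes over $X\setminus X_0$ and over the vertices of every closed triangle that meets $Z$. Put
$$
\tilde q[u]:=\sum_{\tilde x}q_{xx}u(\tilde x)^2+2\sum_{\tilde x\tilde y}q_{xy}u(\tilde x)u(\tilde y),
$$
where the sums run over the lifted vertices and edges. Let
\begin{equation}\label{push}
f_u(x):=\Big(\sum_{\tilde x\text{ over }x}u(\tilde x)^2\Big)^{1/2}.
\end{equation}
The lifts of an edge match the fibres over its ends, so the Cauchy--Schwarz inequality gives $\tilde q[u]\ge q[f_u]$.

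\begin{proposition}\label{prop}
There is an absolute constant $C$ with the following property. For every discrete Schr\"odinger form $q$, there is a set $Z_0$ of at most $CN_-(q)$ barycentres of cells of $\mathcal T$ such that $\tilde q[u]\ge0$ for every finite $Z\supseteq Z_0$ and every admissible $u$.
\end{proposition}

Let us show that this implies \eqref{upper}. Suppose that $N:=N_-(\E_\nu)<\infty$. Divide $[-k,k]^2$ into squares of side $2^{-k}$, and cut each of them along a diagonal. Joining the boundary vertices to $\infty$, one gets a triangulation of $\Sp=\R^2\cup\{\infty\}$. Let $X_0$ consist of the vertices whose closed stars lie in $\Omega\cap(-k,k)^2$. Let $I$ denote piecewise linear interpolation of functions supported in $X_0$, and put
\begin{equation}\label{qk}
q_k[f]:=\int a|\nabla If|^2\,dx-\int(If)^2\,d\nu_++\int I(f^2)\,d\nu_- .
\end{equation}
On each triangle, $|\nabla If|^2$ is a multiple of the sum of $|\nabla_ef|^2$ over the two legs. The second term in \eqref{qk} has non-positive entries, and the third is diagonal. So $q_k$ is a discrete Schr\"odinger form. Since $I(f^2)\ge(If)^2$, one has $q_k[f]\ge\E_\nu[If]$, and hence $N_-(q_k)\le N$.

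Let $Z_k$ be the set given by Proposition \ref{prop}, together with $\infty$. Along a subsequence, $Z_k$ converges in the Hausdorff metric of $\Sp$ to a set $Z\cup\{\infty\}$ with $Z\subset\R^2$ and $|Z|\le CN$.

Take $w\in C_0^\infty(p^{-1}(\Omega))$. Surround the points of $Z\cup\{\infty\}$ by disjoint closed discs that miss $p(\supp w)$, and let $O$ be the complement of these discs. Then $p^{-1}(O)$ is the universal covering of $O$. For large $k$, the set $Z_k$ misses $O$ and meets each of the discs. Hence $\pi_1(O)\to\pi_1(\Sp\setminus Z_k)$ is injective, and $p^{-1}(O)$ embeds, as a covering of $O$, in the universal covering of $\Sp\setminus Z_k$.

For large $k$, the restriction of $w$ to the lifted vertices is admissible. So $\tilde q_k[w]\ge0$, and $\tilde q_k[w]$ is given by \eqref{qk} with the integrals taken over $p^{-1}(O)$. The functions $Iw$, $\nabla Iw$ and $I(w^2)$ are supported in a fixed compact set and converge uniformly to $w$, $\nabla w$ and $w^2$. Therefore $\widetilde\E_{\nu,Z}[w]\ge0$, which proves \eqref{upper}.

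\section{Proof of Theorem \ref{mainthm}}\label{proof}

Estimate \eqref{lower} is proved in the Appendix, so it remains to prove Proposition \ref{prop}. We may assume that
\begin{equation}\label{generic}
X_0=X,\qquad q_{xy}<0\ \text{ for }xy\in E,\qquad\text{no principal minor of $q$ vanishes}.
\end{equation}
Indeed, consider the form
$$
q[f|_{X_0}]+\varepsilon\sum_e|\nabla_ef|^2+\varepsilon'\sum_Xf^2+R\sum_{X\setminus X_0}f^2,\qquad 0<\varepsilon<\varepsilon'<2\varepsilon .
$$
For $R$ large, depending on $\varepsilon$, its Morse index is at most $N_-(q)$. It satisfies \eqref{generic} for all but finitely many $\varepsilon'$. There are only finitely many possible sets $Z_0$, so one of them works along a sequence $\varepsilon\to0$, and hence works for $q$.

We also assume that $N_-(q)\ge1$, since otherwise $\tilde q[u]\ge q[f_u]\ge0$. The parameter $\Lambda\ge2$ below will be chosen at the end. It is important that it does not appear in (ii)--(iv).

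\begin{lemma}\label{gauge}
There are a function $h>0$ on $X$, a measure $\mu$ on $X$, and a map $\phi$ from $X$ to the unit sphere of a Euclidean space such that the following holds with $c_{xy}:=-q_{xy}h(x)h(y)/\Lambda$:\\
{\rm(i)} $q[hf]=\Lambda\D[f]-\mu(f^2)$ for all $f$;\\
{\rm(ii)} $\mu(f^2)\le2\D[f]$ if $\mu(\supp f)\le1/2$;\\
{\rm(iii)} $\sum_{y:\,xy\in E}c_{xy}|\phi(x)-\phi(y)|^2\le4\mu(x)$ for all $x$;\\
{\rm(iv)} $\mu(\{y:|\phi(y)-\phi(x)|\le1\})\le4$ for all $x$.
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the closed convex set of diagonal matrices $W\ge0$ with $q+W\ge0$. The matrices $q+2W$, $W\in\mathcal W$, are uniformly positive definite. Otherwise there would be $W_n\in\mathcal W$ and unit vectors $f_n\to f$ with $W_n[f_n]\to0$ and $q[f_n]\to0$. Then $W_n\to0$ on $\supp f$, so $q\ge0$ on functions supported there, while $q[f]=0$. This contradicts \eqref{generic}.

Fix a continuous function $k:\R\to[0,1]$ with $k(b)=1$ for $b\ge1/(1+\Lambda)$ and $k(b)=0$ for $b\le1/(1+2\Lambda)$. Define $\Psi\in C^1(\R)$ by $\Psi(0)=0$ and
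$$
2+(1-2b)\Psi'(b)=k(b)/b ,
$$
where $k(b)/b$ is zero near $b=0$. There is no singularity at $b=1/2$, because $\Psi'(b)=1/b$ near that point. Consider
$$
\Phi(W):=\ln\det(q+2W)+\operatorname{tr}\Psi\big((q+2W)^{-1/2}W(q+2W)^{-1/2}\big).
$$
The argument of $\Psi$ lies between $0$ and $1$, and the determinant tends to infinity as $W\to\infty$ in $\mathcal W$. So $\Phi$ attains its minimum at some $W\in\mathcal W$.

Choose a $(q+2W)$-orthonormal basis $\{v_j\}$ with $Wv_j=b_j(q+2W)v_j$. For $b_j>0$, put $u_j:=v_j/\sqrt{b_j}$, $\lambda_j:=1/b_j-1\ge0$ and $k_j:=k(b_j)$. The vectors $u_j$ are $W$-orthonormal, and $(q+W)u_j=\lambda_jWu_j$. Also, $k_j=1$ if $\lambda_j\le\Lambda$, and $k_j=0$ if $\lambda_j\ge2\Lambda$. First order perturbation theory gives
$$
\frac{\partial\Phi}{\partial W(x)}=\sum_j\big(2+(1-2b_j)\Psi'(b_j)\big)v_j(x)^2=\sum_{b_j>0}k_ju_j(x)^2=:R(x).
$$

By the Perron--Frobenius theorem, the lowest eigenvalue of $q+W$ is simple and has a positive unit eigenvector $h_0$. It is a smooth concave function of $W$ with gradient $h_0^2$, and it is positive for large $W$. The Kuhn--Tucker conditions therefore give $\theta\ge0$ such that $R\ge\theta h_0^2$, with equality where $W>0$. Moreover, $(q+W)h_0=0$ if $\theta>0$. Since $N_-(q)\ge1$, some $b_j$ exceeds $1/2$. Hence $\sum_xW(x)R(x)=\sum_jk_j\ge1$, and so $\theta>0$. Put
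$$
h:=\sqrt\theta\,h_0,\qquad\mu:=Wh^2,\qquad\psi_j:=u_j/h,\qquad\phi:=(\sqrt{k_j}\,\psi_j)_j .
$$
The equation $(q+W)h=0$ gives $(q+W)[hf]=\Lambda\D[f]$, which is (i). The functions $\psi_j$ are orthonormal in $L^2(\mu)$, and
\begin{equation}\label{eig}
\Lambda\sum_{y:\,xy\in E}c_{xy}(\psi_j(x)-\psi_j(y))=\lambda_j\mu(x)\psi_j(x).
\end{equation}

We know that $|\phi|\ge1$, with equality on $\supp\mu$. At the other vertices, $\phi$ is a convex combination of its values at the neighbours, by \eqref{eig}. The maximum principle now gives $|\phi|\equiv1$. Multiplying \eqref{eig} by $k_j\psi_j(x)$ and summing over $j$, one gets
$$
\frac\Lambda2\sum_yc_{xy}|\phi(x)-\phi(y)|^2=\mu(x)\sum_j\lambda_jk_j\psi_j(x)^2\le2\Lambda\mu(x),
$$
which is (iii). Next, $\mu(\langle\phi,\phi(x)\rangle^2)\le1$ by orthonormality, and $\langle\phi,\phi(x)\rangle\ge1/2$ on the set in (iv). This proves (iv).

Finally, let $\hat f_j:=\mu(f\psi_j)$. Expanding $hf$ in the basis $\{v_j\}$ gives $\mu(f^2)=\sum\hat f_j^2$ and $\Lambda\D[f]\ge\sum\lambda_j\hat f_j^2$. Since $\sum_{\lambda_j\le\Lambda}\psi_j^2\le1$, the Cauchy--Schwarz inequality yields $\sum_{\lambda_j\le\Lambda}\hat f_j^2\le\mu(\supp f)\,\mu(f^2)$. This implies (ii).
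\end{proof}

We keep the notation of this lemma, and write $\ell^\phi_{xy}:=|\phi(x)-\phi(y)|$. By (iv), balls of radius $1$ for the lengths $\ell^\phi$ have $\mu$-measure at most $4$.

\begin{lemma}\label{mass}
$\mu(X)\le8K(\varepsilon)N_-(q)$, where $\varepsilon:=1/(280\Lambda)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{separator} to $\ell^\phi$ and $m=\mu/4$. By (iii),
$$
\sum_i\D[\chi_i]\le2\varepsilon^2\mu(X)+64\mu(Y)\le66\varepsilon\mu(X).
$$
Hence
$$
\sum_i\big(\mu(\chi_i^2)-2\Lambda\D[\chi_i]\big)\ge(1-\varepsilon-132\Lambda\varepsilon)\mu(X)\ge\mu(X)/2 .
$$
No term exceeds $4K(\varepsilon)$, so at least $\mu(X)/(8K(\varepsilon))$ terms are positive. An edge meets at most two of the supports, and therefore $\D[\sum t_i\chi_i]\le2\sum t_i^2\D[\chi_i]$. By (i), $q$ is negative definite on the span of the functions $h\chi_i$ that give positive terms.
\end{proof}

\begin{lemma}\label{kappa}
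Let $\eta:=1/(4160\alpha^2)$. There is a measure $\kappa$ on $E$ such that
\begin{equation}\label{iso}
\kappa(\partial S)\ge\eta\mu(S)\quad\text{whenever }\mu(S)\le1/8 ,
\end{equation}
and the measure $\omega(x):=\sum_{y:\,xy\in E}\kappa_{xy}^2/c_{xy}$ satisfies
\begin{equation}\label{formbd}
\omega(f^2)\le\D[f]+\mu(f^2),\quad\forall f .
\end{equation}
\end{lemma}
\begin{proof}
Let $S$ run over the sets with $\mu(S)\le1/8$. For numbers $\pi_S\ge0$ and a function $\rho\ge0$ on $X$ with $\sum\pi_S+\sum\rho(x)=1$, put
$$
\mathcal L(\kappa;\pi,\rho):=\sum_S\pi_S\big(\eta\mu(S)-\kappa(\partial S)\big)+\omega(\rho)-\D[\sqrt\rho]-\mu(\rho).
$$
Since $\D[|f|]\le\D[f]$, it is enough to find $\kappa\ge0$ with $\max_{\pi,\rho}\mathcal L\le0$. The function $\mathcal L$ is continuous, convex in $\kappa$ and concave in $(\pi,\rho)$, and its maximum tends to infinity with $\kappa$. By the minimax theorem \cite{Si}, we may let $\kappa$ depend on $(\pi,\rho)$.

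Put $\sigma:=\sum\pi_S1_S$ and $\tau:=\sigma+\rho$. For $e=xy$, put $\tau_e:=\tau(x)+\tau(y)$ and $t_e:=\sum_{S:\,e\in\partial S}\pi_S$. Quotients with $\tau_e=0$ are read as zero. The choice $\kappa_e:=c_et_e/(2\tau_e)$ gives
$$
\mathcal L\le\eta\mu(\sigma)-\tfrac14I-\D[\sqrt\rho]-\mu(\rho),\qquad I:=\sum_ec_et_e^2/\tau_e .
$$

To estimate $\mu(\sigma)$, consider the probability vectors
$$
\Pi(x):=\tau(x)^{-1}\big((\pi_S1_S(x))_S,\ \rho(x)\big),
$$
defined arbitrarily where $\tau=0$, and the lengths $\ell_{xy}:=\|\Pi(x)-\Pi(y)\|_1$. Let $s_e:=t_e+|\nabla_e\rho|$. Then $|\nabla_e\sqrt\tau|^2\le s_e^2/\tau_e$. If $\tau(x),\tau(y)>0$, then $\ell_e\le2s_e/\max\{\tau(x),\tau(y)\}$. So in all cases
$$
\ell_e^2\min\{\tau(x),\tau(y)\}\le8s_e^2/\tau_e,\qquad s_e^2/\tau_e\le2t_e^2/\tau_e+4|\nabla_e\sqrt\rho|^2 .
$$
Corollary \ref{local} with $f=\sqrt\tau$ now provides functions $f_i$ with
$$
\sum_i\mu(f_i^2)\ge\tfrac12\mu(\tau),\qquad\sum_i\D[f_i]\le130\alpha^2\big(2I+4\D[\sqrt\rho]\big).
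$$

Suppose that $\sigma(x)\ge\tau(x)/2$ at some $x\in\supp f_i$. For every $y\in\supp f_i$ one has $\|\Pi(x)-\Pi(y)\|_1\le1/2$. So the coordinates at which $\Pi(y)$ vanishes carry at most $1/4$ of $\Pi(x)$, and $\sum_{S\ni y}\Pi_S(x)\ge1/4$. Integration in $y$ gives
$$
\tfrac14\mu(\supp f_i)\le\sum_S\Pi_S(x)\mu(S)\le\tfrac18 .
$$
Hence $\mu(f_i^2)\le2\D[f_i]$ by (ii). If there is no such $x$, then $f_i^2\le2\rho$. Consequently,
$$
\mu(\sigma)\le2\sum_i\mu(f_i^2)\le4\sum_i\D[f_i]+4\mu(\rho)\le\eta^{-1}\big(\tfrac14I+\D[\sqrt\rho]+\mu(\rho)\big),
$$
and $\mathcal L\le0$.
\end{proof}

\begin{lemma}\label{clusters}
There is an absolute constant $\gamma>0$ and there are disjoint sets $U_j\subseteq X$ with $\mu(U_j)>1/8$ such that
\begin{equation}\label{wellconn}
\kappa(\partial S\cap E(U_j))\ge2\gamma\mu(S)\mu(U_j\setminus S),\quad\forall S\subseteq U_j ,
\end{equation}
and, with $U:=\bigcup_jU_j$,
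\begin{equation}\label{control}
\mu(f^2)\le\frac{12}\eta\sum_e\kappa_e|\nabla_e(f^2)|+4\mu(f^21_U)+\frac15\D[f],\quad\forall f .
\end{equation}
\end{lemma}
\begin{proof}
Put $\varepsilon:=\eta/310$, $K':=21K(\varepsilon)$ and $\gamma:=\eta/(4K')$. Choose a partition $\{A_i\}$ of $X$ that minimises
$$
\kappa(F)+\gamma\sum_i\mu(A_i)^2 ,
$$
where $F$ is the set of edges joining different parts. Let $U_j$ be the parts of measure greater than $1/8$. Comparison with the partition in which $U_j$ is split into $S$ and $U_j\setminus S$ gives \eqref{wellconn}.

Let $\mu(S)\le K'$. Comparison with the partition into $S$ and the sets $A_i\setminus S$ gives
$$
\kappa(F\cap E(S))\le\kappa(\partial S)+\gamma\mu(S)^2\le\kappa(\partial S)+\eta\mu(S)/4 .
$$
Applying \eqref{iso} to the sets $S\cap A_i$ with $\mu(A_i)\le1/8$, one gets
$$
\eta\mu(S\setminus U)\le\kappa(\partial S)+2\kappa(F\cap E(S))\le3\kappa(\partial S)+\eta\mu(S)/2 .
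$$
Thus
\begin{equation}\label{bounded}
\mu(S)\le\frac6\eta\,\kappa(\partial S)+2\mu(S\cap U)\quad\text{if }\mu(S)\le K' .
\end{equation}

To remove the restriction on $\mu(S)$, we use the lengths $\ell^\phi$ and the measure $m:=\omega+4\mu$. By (iii) and the inequality $2\kappa\ell\le\kappa^2/c+c\ell^2$,
\begin{equation}\label{star}
\sum_{e\ni x}\kappa_e\ell^\phi_e\le m(x).
\end{equation}
The function $g:=\min\{1,\max\{0,2-2d(x,\cdot)\}\}$ equals $1$ on $B(x,1/2)$. By (iii) and (iv), $\mu(g^2)\le4$ and $\D[g]\le64$. So \eqref{formbd} gives $m(B(x,1/2))\le84$.

Now let $S$ be arbitrary, and apply Lemma \ref{separator} to the measure $m1_S/84$. The functions $\chi_i1_S$ have supports of $\mu$-measure at most $K'$, and $m(Y\cap S)\le\varepsilon m(S)$. Hence, by \eqref{star},
$$
\sum_i\mu(\chi_i1_S)\ge\mu(S)-\varepsilon m(S),\qquad\sum_{i,e}\kappa_e|\nabla_e(\chi_i1_S)|\le\kappa(\partial S)+5\varepsilon m(S).
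$$
Apply \eqref{bounded} to the level sets of $\chi_i1_S$, use \eqref{coarea}, and sum over $i$. Since $\varepsilon(1+30/\eta)\le1/10$, the result is
$$
\mu(S)\le\frac6\eta\,\kappa(\partial S)+2\mu(S\cap U)+\frac1{10}\,m(S).
$$
Integrate this over the level sets of $f^2$. As $m(f^2)\le\D[f]+5\mu(f^2)$ by \eqref{formbd}, one obtains \eqref{control}.
\end{proof}

For an admissible $u$ and an edge $e=xy$, put
$$
\ell^u_e:=\sum_{\tilde x\tilde y\text{ over }e}|u(\tilde x)^2-u(\tilde y)^2|\ \ge\ |\nabla_e(f_u^2)| .
$$

\begin{lemma}\label{cover}
Let $\mu'$ and $\kappa'$ satisfy \eqref{exp}, and let $Z$ contain the corresponding set $Z_0$ from Lemma \ref{three}. Then, for every admissible $u$,
$$
\mu'(f_u^2)\le C_1\sum_e\kappa'_e\ell^u_e,\qquad C_1:=840(\alpha+1)+2 .
$$
\end{lemma}
\begin{proof}
Write $M:=\sum_e\kappa'_e\ell^u_e$, and let $n_0$ be a $\mu'$-median of $f_u^2$. By \eqref{exp} and \eqref{coarea}, $\mu'(f_u^2)\le n_0+2M$. Suppose, for a contradiction, that $n_0>840(\alpha+1)M$. After rescaling $u$, we may take $n_0=1$.

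Theorem \ref{KPR}(b) for the lengths $\ell^u$ gives a partition into sets of diameter at most $1/7$ for which the edges joining different parts have weight at most $7\alpha M$. Let $E'$ consist of these edges and of all edges with $\ell^u_e>1/7$. Then $\kappa'(E')\le7(\alpha+1)M<1/120$. Let $\Gamma$ be the component from Lemma \ref{three}. Since $\mu'(\Gamma)>1/2$, it contains a vertex $x_0$ with $f_u(x_0)^2\ge1$.

Each vertex $x$ of $\Gamma$ is joined to $x_0$ by a path $P_x$ in $(X,E)$ of length at most $1/7$, with $P_{x_0}$ trivial. The function $f_u$ is positive along these paths. As $u$ is admissible, the paths and $\Gamma$ miss $Z$. By Lemma \ref{three}, $\Gamma$ separates the three points of $Z_0$ from each other. Alexander duality then shows that $H_1(\Gamma)\to H_1(\Sp\setminus Z_0)\cong\mathbb Z^2$ is onto. So the image of $\pi_1(\Gamma,x_0)$ in the free group $\pi_1(\Sp\setminus Z,x_0)$ is not cyclic, and hence not abelian.

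This image lies in the subgroup generated by the loops $P_x\cdot xy\cdot P_y^{-1}$, where $xy$ is an edge of $\Gamma$. Therefore two of these loops represent non-commuting elements $g_1,g_2$. They freely generate a free group $\mathcal F$, which acts freely on the fibre over $x_0$. Let $v$ be the restriction of $u^2$ to this fibre. Both loops have length at most $3/7$, so
$$
\|v\circ g_i-v\|_1\le3/7,\qquad\|v\|_1\ge1 .
$$
Identify each orbit with $\mathcal F$, and let $A_i^\pm$ be the set of points whose reduced word begins with $g_i^{\pm1}$. The fibre equals $A_i^+\cup g_iA_i^-$, and hence
$$
\|v\|_1\le v(A_i^+)+v(A_i^-)+3/7,\qquad i=1,2 .
$$
The four sets $A_i^\pm$ are disjoint. Adding the two inequalities gives $\|v\|_1\le6/7$, a contradiction.
\end{proof}

We can now prove Proposition \ref{prop}. By \eqref{wellconn}, the measures
$$
\mu':=\frac{\mu1_{U_j}}{\mu(U_j)},\qquad\kappa':=\frac{\kappa1_{E(U_j)}}{2\gamma\mu(U_j)^2}
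$$
satisfy \eqref{exp} for every $j$. Let $Z_0$ be the union of the corresponding sets from Lemma \ref{three}. There are at most $8\mu(X)$ sets $U_j$, so $|Z_0|\le24\mu(X)$.

Let $Z\supseteq Z_0$, let $u$ be admissible, and put $f:=f_u$. Lemma \ref{cover} gives
$$
\mu(f^21_{U_j})\le\frac{4C_1}\gamma\sum_{e\in E(U_j)}\kappa_e\ell^u_e .
$$
The sets $E(U_j)$ are disjoint, so \eqref{control} implies
$$
\mu(f^2)\le C_2\sum_e\kappa_e\ell^u_e+\frac15\D[f],\qquad C_2:=\frac{12}\eta+\frac{16C_1}\gamma .
$$

Let $\widetilde\D$ be the lift of $\D$, so that $\D[f]\le\widetilde\D[u]$. The Cauchy--Schwarz inequality, used first over the lifts of an edge and then over $E$, gives together with \eqref{formbd}
$$
C_2\sum_e\kappa_e\ell^u_e\le C_2\big(2\widetilde\D[u]\,\omega(f^2)\big)^{1/2}\le C_2^2\widetilde\D[u]+\frac12\big(\widetilde\D[u]+\mu(f^2)\big).
$$
Thus $\mu(f^2)\le(2+2C_2^2)\widetilde\D[u]$. The constant $C_2$ does not depend on $\Lambda$, so we may take $\Lambda:=2+2C_2^2$. Identity (i) is an identity between matrix entries, and hence it lifts:
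$$
\tilde q[hu]=\Lambda\widetilde\D[u]-\mu(f^2)\ge0 .
$$
Every admissible function has the form $hu$. Since $\Lambda$ is now an absolute constant, Lemma \ref{mass} gives $|Z_0|\le CN_-(q)$. This proves Proposition \ref{prop}, and with it \eqref{upper}. \qed

\section{Proofs of the corollaries}\label{corproof}

\begin{proof}[Proof of Corollary \ref{corAP}]
Identify $\Sigma_Z$ conformally with the disc or the plane. Then $\widetilde\E_{\nu,Z}$ is the form of $-\Delta-|p'|^2\,V\circ p$, whose potential belongs to $L^r_{\rm loc}$. By the Allegretto--Piepenbrink theorem (see \cite{Ag}), such a form is non-negative if and only if the corresponding equation has a positive weak solution. It remains to apply Theorem \ref{mainthm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corscreen}]
Combine \eqref{upper} with Lemma \ref{cyclic} below. The last statement holds because all components of the complement of an unbounded closed connected set are simply connected.
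\end{proof}

\begin{proof}[Proof of Corollary \ref{corXi}]
Homogeneity is clear. If $2\le n\le N_-(\E_\nu)$, then \eqref{lower} shows that $\widetilde\E_{\nu,Z}\ge0$ fails whenever $|Z|\le n$. Hence $s_n(\nu)\ge1$ and $\Xi(\nu)\ge n-1$. This proves \eqref{ideal}, and with it the sufficiency of the condition $\Xi(\nu)<\infty$.

Suppose that $N_-(\E_{\lambda\nu})\le A\lambda$ for all large $\lambda$. By \eqref{upper} with $\lambda=n/(CA)$, one has $s_n(\nu)\le CA/n$ for all large $n$. Since $s_n$ is non-increasing, it remains to show that $s_2(\nu)<\infty$.

Fix $\lambda$ and $Z'$ with $\widetilde\E_{\lambda\nu,Z'}\ge0$. Points have zero capacity and zero $\nu$-measure. So Lemma \ref{cyclic} shows that $\E_{\lambda\nu}\ge0$ on every disc containing at most one point of $Z'$, and on the exterior of a large disc. Take a finite smooth partition of unity $\sum\chi_i^2=1$ subordinate to such sets. Summing the inequalities $\E_{\lambda\nu}[\chi_if]\ge0$, one gets
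$$
\lambda\int f^2\,d\nu\le\int|\nabla f|^2\,dx+\int f^2\sum_i|\nabla\chi_i|^2\,dx ,
$$
where $\sum|\nabla\chi_i|^2$ is bounded and compactly supported.

Let $|Z|=2$ and $w\in C_0^\infty(\Sigma_Z)$, and define $f$ from $w$ as in \eqref{push}. Then $\int f^2d\nu=\int w^2d\tilde\nu$ and $\int|\nabla f|^2\le\int|\nabla w|^2$. Let $\varrho_Z|dx|^2$ be the complete hyperbolic metric of $\R^2\setminus Z$. The spectrum of the hyperbolic plane begins at $1/4$, so $\int f^2\varrho_Z\,dx\le4\int|\nabla w|^2$. As $\varrho_Z$ is bounded away from zero on bounded sets, it follows that $s(\nu,Z)<\infty$.
\end{proof}

\section{Concluding remarks}\label{remarks}

Estimate \eqref{lower} cannot be improved. For $\nu=\frac14\varrho_Z\,dx$ with $|Z|\ge2$, one has $\beta(\nu)\le|Z|$. The surface $\R^2\setminus Z$ is a union of $|Z|-1$ pairs of pants. If the geodesics separating them are short, it has $|Z|-1$ eigenvalues below $1/4$, and then \eqref{lower} is an equality. Atoms have to be excluded from \eqref{lower}, since $N_-(\E_\nu)=\beta(\nu)=1$ for the Dirac measure.

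Because Theorem \ref{mainthm} does not change the potential, it can be applied at every energy. Let $\nu$ be non-atomic, and let $E_1\le E_2\le\dots$ be the min-max values of $\E_\nu$ relative to $\int w^2\varrho\,dx$, where $\varrho>0$ is continuous and $E_1>-\infty$. Let $\Lambda_n$ be the supremum, over $|Z|\le n$, of the infimum of the lifted Rayleigh quotient. Take $C$ to be an integer. Applying the theorem to $\nu+E\varrho\,dx$, one gets
$$
E_{k+1}\le\Lambda_{Ck}\le E_{Ck},\qquad k\ge1 .
$$
The second inequality is of Otal--Rosas type, and the first is its converse.

Two questions remain open. The constant $C$ produced by the proof is very large, and we do not know its optimal value. Also, $\Xi$ is defined through best constants in an inequality on the disc, not as a combination of integral norms, as envisaged in \cite{KS}. We do not know a more explicit expression for it that is valid for potentials of arbitrary sign.

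\section{Appendix: Proof of \eqref{lower}}

The first lemma is the easy direction of Brooks' theorem on amenable coverings \cite{Br}. The argument that follows it is a planar version of the method of \cite{Se,OR,BMM2}.

\begin{lemma}\label{cyclic}
Let $\widetilde\E_{\nu,Z}\ge0$, and let $G\subseteq\R^2\setminus Z$ be a domain such that the image of $\pi_1(G)$ in $\pi_1(\R^2\setminus Z)$ is cyclic. Then $\E_\nu\ge0$ on $\Lip(G\cap\Omega)$.
\end{lemma}
\begin{proof}
If the image is trivial, then $G$ lifts homeomorphically. Otherwise, a component of $p^{-1}(G)$ is an infinite cyclic covering of $G$. Choose a smooth function $\vartheta$ on it that increases by $1$ under the generating deck transformation. For $f\in\Lip(G\cap\Omega)$ and $0\ne\zeta\in C_0^\infty(\R)$, put $w_R:=(f\circ p)\,\zeta(\vartheta/R)$. Summation over the sheets gives Riemann sums for $\int\zeta^2$, and the terms involving $\zeta'$ remain bounded. Hence $R^{-1}\widetilde\E_{\nu,Z}[w_R]\to\E_\nu[f]\int\zeta^2$ as $R\to\infty$.
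\end{proof}

Let $\widetilde\E_{\nu,Z}\ge0$, where $Z=\{z_1,\dots,z_n\}$, and put $z_0:=\infty$. Let $\E_\nu$ be negative definite on a space of dimension $N\ge1$. Since $\nu$ has no atoms and $a$ is bounded, logarithmic cut-offs allow us to assume that this space lies in $C_0^\infty(\Omega\setminus Z)$. Let $\mathcal S$ be its unit sphere.

For $2\le j\le n$, let $O_j^\pm$ be the set of $u\in\mathcal S$ for which there is a compact connected set $K\subset\{\pm u>0\}$ with the following two properties:\\
(a) the component of $\Sp\setminus K$ containing $z_j$ contains none of $z_0,\dots,z_{j-1}$;\\
(b) the points $z_0,\dots,z_{j-1}$ do not all lie in one component of $\Sp\setminus K$.\\
These sets are open, and $O_j^-=-O_j^+$.

The sets $O_j^+$ and $O_j^-$ are disjoint. Indeed, let $K$ and $K'$ be disjoint and have both properties. Let $A$ be the component of $\Sp\setminus K$ containing $K'$, and let $A'$ be the component of $\Sp\setminus K'$ containing $K$. The set $\Sp\setminus A$ is connected, contains $K$ and misses $K'$, so $A\cup A'=\Sp$. By symmetry, we may assume that $z_j\in A$. Then (a) for $K$ puts $z_0,\dots,z_{j-1}$ in $A'$, contrary to (b) for $K'$.

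The sets $O_j^\pm$ cover $\mathcal S$. Given $u\in\mathcal S$, take a small $t>0$ such that $\pm t$ are regular values of $u$ and $\E_\nu[\max\{|u|-t,0\}]<0$. Then $\E_\nu$ is negative on the restriction of this function to some component $K$ of $\{|u|\ge t\}$. Suppose that at most two components of $\Sp\setminus K$ contain points $z_i$. Filling in the others and enlarging slightly, one gets a disc or an annulus in $\R^2\setminus Z$ containing $K$, contrary to Lemma \ref{cyclic}. So there is a least $j$ for which $z_0,\dots,z_j$ occupy three components, and then $u\in O_j^+\cup O_j^-$.

In particular, $n\ge2$, and the map
$$
u\longmapsto\big(\dist(u,\mathcal S\setminus O_j^+)-\dist(u,\mathcal S\setminus O_j^-)\big)_{j=2}^n
$$
from $\mathcal S$ to $\R^{n-1}$ is continuous, odd and nowhere zero. The Borsuk--Ulam theorem gives $N\le n-1$, which proves \eqref{lower}. \qed

\end{document}
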